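\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\dx}{\mathrm{d}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sgn}{sgn}

\title{Multilayer polynuclear growth on a flat substrate:\\
the scaling limit and the contacts between its lines}
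\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the multilayer polynuclear growth (PNG) model with flat initial condition. Ferrari proved that above a single point its top lines converge to the edge of the Gaussian orthogonal ensemble (GOE). We prove that all lines converge jointly as functions of space and time. The limit is singular with respect to Dyson's Brownian motion with $\beta=1$: neighbouring lines touch, on a discrete set. If each contact is read as a crossing, one obtains curves which cross pairwise at most once. We find a Brownian Gibbs property that includes the contacts, and we compute their intensity for every pair of neighbouring lines. The starting point is an exact description of the line ensemble at finite time.
\end{abstract}

\section{Introduction}\label{sect1}
In the polynuclear growth (PNG) model a one-dimensional surface grows through islands of unit height, which appear at random and then spread at unit speed. The Robinson--Schensted--Knuth (RSK) construction makes the surface the top member of a stack of lines. In the droplet geometry the stack converges to the Airy line ensemble, which is the edge limit of Dyson's Brownian motion with $\beta=2$ \cite{PS,CH}.

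On a flat substrate the height at one point has the GOE Tracy--Widom law \cite{BR}. Ferrari \cite{F} showed that the whole stack above one point converges to the edge of the GOE spectrum. He conjectured that the dependence of the height on the position is governed by Dyson's Brownian motion with $\beta=1$. He also pointed out an obstacle to studying the stack at several positions: its configurations obey non-local constraints.

The top line is by now well understood. It converges to the Airy$_1$ process \cite{Sa,BFS} and, in space-time, to the flat KPZ fixed point \cite{MQR,DV}. Numerical evidence against the conjecture was given in \cite{BFP}, and the Airy$_1$ covariance is known to decay faster than exponentially \cite{BBF}. For the lower lines we know of no limit theorem involving more than one position.

In this paper we obtain the limit of the whole stack and describe its structure. The convergence builds on the work of Dauvergne and Vir\'ag \cite{DV}, who treat one path in Poisson last passage percolation, and of Dauvergne and Zhang \cite{DZ}, who treat several paths in the Brownian model. The structure comes from making the non-local constraints explicit. It also explains the level repulsion found in \cite{F}. Neighbouring lines touch at isolated points, and around each contact their gap is a three-dimensional Bessel process. The gap therefore spends a time of order $\e^2$ below $\e$, which is the GOE exponent.

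\section{Main results}\label{sect2}
We first fix the model and collect the known results that we use.

\subsection{The multilayer PNG model}
The nucleation events form a Poisson process of intensity $2$ in the $(x,t)$ plane. The PNG model uses those with $t>0$. Its lines $h_0>h_{-1}>\cdots$ start from $h_\ell(x,0)=\ell$. The line $h_0$ grows from the nucleation events, and two islands merging in $h_\ell$ nucleate an island in $h_{\ell-1}$. Put $\lambda_k=h_{1-k}+k-1$, so that $\lambda(x,t)$ is a partition.

Call a $1$-Lipschitz function of time a \emph{path}. Bold letters denote vectors with weakly increasing coordinates, and $y^k=(y,\dots,y)$. Let $W(\bx,s;\by,t)$ be the largest number of events with times in $(s,t]$ on the union of $k$ paths, the $i$th going from $(x_i,s)$ to $(y_i,t)$. It is $-\infty$ if no such paths exist. By Greene's theorem \cite{Gre}, see also \cite{F},
\begin{equation}\label{greene}
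(\lambda_1+\dots+\lambda_k)(y,t)=\max_{\bx}W(\bx,0;y^k,t).
\end{equation}
The rescaled quantities are
\begin{align*}
\h^T_k(y,t)&=T^{-1/3}\big(\lambda_k(yT^{2/3},tT)-2tT\big),\\
L_T(\bx,s;\by,t)&=T^{-1/3}\big(W(T^{2/3}\bx,sT;T^{2/3}\by,tT)-2k(t-s)T\big).
\end{align*}
Concatenation of paths shows that $L_T$ is superadditive in time.

\subsection{Random matrices and the directed landscape}
Let $a_1>a_2>\cdots$ be the edge limit of the GOE eigenvalues, normalized so that $a_1$ has the law $F_1$ of \cite{TW}. We write
\begin{equation}\label{defn}
n(a)=\int_a^\infty\big(\Ai'(s)^2-s\Ai(s)^2\big)\dx s
=\tfrac13\big(2a^2\Ai^2-2a\Ai'^2-\Ai\Ai'\big)(a).
\end{equation}

The directed landscape $\cL(x,s;y,t)$, $s<t$, is the random continuous superadditive function of \cite{DOV}. The length $\|\pi\|$ of a continuous function $\pi$ is the infimum of $\sum_j\cL(\pi(t_{j-1}),t_{j-1};\pi(t_j),t_j)$ over partitions of its time interval. The value $\cL(\bx,s;\by,t)$ is the supremum of $\sum_i\|\pi_i\|$ over families with these endpoints that are disjoint on $(s,t)$. We use the following facts.

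\begin{itemize}
\item[(L1)] $\cL$ is independent on disjoint time strips. Its law is invariant under translations, reflection of space and reversal of time. On each bounded set, $|\cL(x,s;y,t)+(y-x)^2/(t-s)|\le C(t-s)^{1/4}$ with a random $C$ \cite{DOV}. It is mixing under spatial shifts \cite{BSS}.
\item[(L2)] Almost surely $\cL(\bx,s;\by,t)$ is continuous, and the supremum is attained for all arguments \cite{DZ}.
\item[(L3)] There is a parabolic Airy line ensemble $B$ such that \cite[Sections 1 and 5]{DZ}
\begin{equation}\label{GT}
\cL(0^k,0;\by,1)=\max_z\sum_{i=1}^k\Big(B_1(y_i)-\sum_{m=1}^{i-1}(B_m-B_{m+1})(z_{i,m})\Big).
\end{equation}
Here $z_{i,0}=y_i$ and $z_{i-1,m-1}\le z_{i,m}\le z_{i,m-1}$ for $1\le m<i$. This is last passage across the top $k$ lines, written in terms of the jump times. For $\by=y^k$ it equals $\sum_{i\le k}B_i(y)$.
\item[(L4)] $(B_i(y)+y^2)_i$ is stationary and reflection invariant. $B$ has the Gibbs property of non-intersecting Brownian motions of variance $2$ \cite{CH}. On a compact interval the increments of $B_1,\dots,B_k$ have a bounded density with respect to independent such motions \cite{D}. For fixed $a<b$, the maximum of $\sum_{m=1}^K(B_m(z_{m-1})-B_m(z_m))$ over $a=z_0\le\dots\le z_K=b$ is $\Or(\sqrt K)$ in probability \cite[Section 6]{DOV}.
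\item[(P1)] Along any sequence $T\to\infty$ there is a coupling in which, for $k=1$, almost surely $L_T\to\cL$ uniformly on compact sets \cite{DV}.
\item[(P2)] $L_T(0^k,s;0^k,t)$ converges in law to $\cL(0^k,s;0^k,t)$, by \cite{BOO} and (L3). For $|y-x|\le t-s$ and $A=(t-s)^2-(y-x)^2$, the $L^p$ norm of $W(x^k,s;y^k,t)-2k\sqrt A$ is at most $C_{k,p}(1+A)^{1/6}$. This is the Poissonized form of the moment bounds in \cite{BDR}.
\end{itemize}

\subsection{Scaling limit}
Define the \emph{flat line ensemble} $(\h_k)_{k\ge1}$ by
\begin{equation}\label{defh}
(\h_1+\dots+\h_k)(y,t)=\max_{\bx}\cL(\bx,0;y^k,t).
\end{equation}
For a smooth test function $f$ of compact support put
\[
\eta_T(f;y,t)=\sum_{\ell\le0}f\big(2^{2/3}T^{-1/3}(h_\ell(yT^{2/3},tT)-2tT)\big),\qquad
\eta(f;y,t)=\sum_{k\ge1}f\big(2^{2/3}\h_k(y,t)\big).
\]

\begin{theorem}\label{thmConv}
The functions $\h_k$ are continuous. In the coupling {\rm(P1)}, for every $k$, $\h^T_k\to\h_k$ in probability, uniformly on compact subsets of $\R\times(0,\infty)$. Moreover, for any points $(y_i,t_i)$ and test functions $f_i$,
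\begin{equation}\label{moments}
\lim_{T\to\infty}\E\prod_{i=1}^m\eta_T(f_i;y_i,t_i)=\E\prod_{i=1}^m\eta(f_i;y_i,t_i).
\end{equation}
\end{theorem}

From now on $\h_k(y)=\h_k(y,1)$. The main theorem of \cite{F} is the limit (\ref{moments}) with all points equal to $(0,1)$, expressed through the GOE. We use it to identify the one-point law: $(2^{2/3}\h_k(y))_k$ is distributed as $(a_k)_k$. The top line is a rescaled Airy$_1$ process.

Let $R_k=\h_k-\h_{k+1}$, and let $Z_k=\{y:R_k(y)=0\}$ be the set of \emph{contacts} of lines $k$ and $k+1$. Fix $I=[a,b]$ and boundary values of these two lines, with gaps $r,r'>0$. We define two laws $Q^0,Q^1$ for the pair on $I$. Under both, the sum is a Brownian bridge independent of the gap, and both sum and gap have variance parameter $4$.
\begin{itemize}
\item Under $Q^0$ the gap is a three-dimensional Bessel bridge from $r$ to $r'$. Thus the lines are Brownian bridges conditioned not to meet.
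\item Under $Q^1$ a contact point $\tau$ is chosen with density proportional to $p_r(\tau-a)p_{r'}(b-\tau)$, where $p_r(s)=s^{-3/2}e^{-r^2/8s}$. The gap then consists of independent three-dimensional Bessel bridges from $r$ to $0$ and from $0$ to $r'$.
\end{itemize}
Let $\sE$ be the event that neither $Z_{k-1}$ nor $Z_{k+1}$ meets $I$, with $Z_0=\emptyset$. Let $\sC$ be the event that $Z_k$ meets $I$.

\begin{theorem}\label{thmStruct}
\begin{itemize}
\item[(a)] Condition on $\h_j(y)$ for all $(j,y)\notin\{k,k+1\}\times(a,b)$, on $\sE$, and on whether $\sC$ occurs. Then $(\h_k,\h_{k+1})$ has the law $Q^1(\,\cdot\,|\sE)$ on $\sC$, and $Q^0(\,\cdot\,|\sE)$ on its complement.
\item[(b)] Almost surely every $Z_k$ is locally finite, and $Z_k\cap Z_{k+1}=\emptyset$.
\item[(c)] Almost surely there are continuous $g_1,g_2,\ldots:\R\to\R$ whose decreasing rearrangement at each $y$ is $(\h_k(y))_k$, such that any two of them meet at most once, and cross if they meet.
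\end{itemize}
\end{theorem}

The contacts can be counted exactly. Put $\nu_k(\varphi)=\E\sum_{y\in Z_k\cap[0,1]}\varphi(\h_k(y))$, and let $\rho_k=\nu_k(1)$ be the intensity of $Z_k$. Set $\nu_0=0$.

\begin{theorem}\label{thmInt}
For $k\ge1$ and $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{local}
\nu_{k-1}(\varphi)+\nu_k(\varphi)=\tfrac13\,\E\big[\varphi''(\h_k(0))-4\h_k(0)\varphi(\h_k(0))\big].
\end{equation}
The contacts of all lines together have intensity $n(2^{2/3}\xi)\,\dx y\,\dx\xi$ in the plane of position and height. Furthermore $0<\rho_k<\infty$, the set $Z_k$ has almost surely asymptotic density $\rho_k$, and
\begin{equation}\label{rho}
\rho_k=-\frac{2^{4/3}}3\sum_{j=1}^k(-1)^{k-j}\,\E a_j .
\end{equation}
\end{theorem}

By (L2), $Z_1$ consists of the points joined to the substrate by two disjoint geodesics. The value $\rho_1=-2^{4/3}\E a_1/3\approx1.013$ agrees with the shock intensity of the flat KPZ fixed point, which Gu, Quastel and Xian \cite{GQX} recently obtained from the Airy$_1$ process by a different method. The point-to-point analogue of $R_1$ is studied in \cite{DP}.

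\begin{corollary}\label{corDyson}
Let $(X_k)$ be the edge limit of the stationary Dyson Brownian motion with $\beta=1$ \cite{La}, in any units of time and height. For every $k$ the laws of $(X_k,X_{k+1})$ and $(\h_k,\h_{k+1})$ are mutually singular. The laws of $X_1$ and $\h_1$ also differ.
\end{corollary}

The last statement disproves the conjecture of \cite{F} in its original form, and is a quick consequence of \cite{BBF}. We do not obtain closed formulas for the lower lines at several positions, and we leave open whether every two of the curves $g_j$ do cross.

Section~\ref{sect3} describes the line ensemble at finite time. Section~\ref{sect4} proves Theorem~\ref{thmConv}. Section~\ref{sect5} computes the probability of small GOE gaps, and Section~\ref{sect6} proves the remaining results. Two uniform bounds are deferred to the appendix.

\section{Line ensemble at finite time}\label{sect3}

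\subsection{Families of paths}
For a family $\pi$ of paths, let $|\pi|$ be the number of events on their union. Sorting the paths pointwise preserves the union, so we take all families ordered. A member may be identically $\pm\infty$, and then stands for an absent path.

\begin{lemma}\label{planar}
\begin{itemize}
\item[(a)] $|\pi|+|\pi'|\le|\pi\wedge\pi'|+|\pi\vee\pi'|$, where minimum and maximum are taken member by member.
\item[(b)] $k\,W(\bx,s;\by,t)\ge\sum_{i=1}^kW(x_i^k,s;y_i^k,t)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) An event on one of the old families lies on one of the new ones. An event on both $\pi_i$ and $\pi'_j$, with $i\le j$ say, lies on $\pi_i\vee\pi'_i$ and on $\pi_j\wedge\pi'_j$.

(b) Sort the $k^2$ paths of the optimal families on the right as $\gamma_1\le\dots\le\gamma_{k^2}$. Each of the $k$ families $(\gamma_i,\gamma_{i+k},\dots)$ joins $\bx$ to $\by$. An event on $m$ of the original families lies on $m$ consecutive paths $\gamma_j$, hence on at least $m$ of the new families.
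\end{proof}

Part (a) gives the usual quadrangle inequality. For a fixed time interval,
\begin{equation}\label{quad}
W(\bx;\by)+W(\bx';\by')\le W(\bx\wedge\bx';\by\wedge\by')+W(\bx\vee\bx';\by\vee\by').
\end{equation}

\subsection{Allowed configurations and their measure}
Fix $T$ and write $\lambda(z)=\lambda(z,T)$. Represent an event $(x,t)$, $t<T$, by the \emph{arc} $[x-(T-t),x+(T-t)]$. The event lies in the backward light cone of $(z,T)$ exactly when its arc contains $z$. Events lie on a common path exactly when their arcs form a \emph{chain}, that is, are nested. Thus $\Lambda_k(z)=\lambda_1(z)+\dots+\lambda_k(z)$ is the largest total size of $k$ disjoint, possibly empty, chains of arcs containing $z$.

This formula defines $\lambda(\cdot)$ for any finite set of arcs with distinct endpoints. By the growth diagram form of RSK \cite{K}, it gives a bijection between the pairings of given endpoints and the sequences of partitions from $\emptyset$ to $\emptyset$ which gain or lose one box at each endpoint. We call such a function $\lambda(\cdot)$ a \emph{configuration}.

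For the flat model the arcs form a Poisson process of intensity $1$, restricted to length at most $2T$. We keep only the arcs inside $[-3T,3T]$, which does not change $\lambda$ on $[-T,T]$. It remains to read the length restriction off the configuration.

For this, scan a configuration from left to right and label its non-empty rows as follows.
\begin{enumerate}
\item A row created at position $z$ receives the label $z$.
\item The label of a row that becomes empty is discarded.
\item After each jump, the labels in each block of rows of equal length are sorted, the largest going to the top row of the block.
\end{enumerate}
The \emph{lifetime} of a label is the distance from its creation to its removal. Two labels exchange their order at most once, because sorting only moves a larger label above a smaller one.

\begin{theorem}\label{thmFinite}
For any finite set of arcs with distinct endpoints, the longest lifetime equals the length of the longest arc. Consequently, the law of $\lambda(\cdot)$ is proportional to Lebesgue measure on the jump positions, restricted to the configurations supported in $[-3T,3T]$ whose lifetimes are at most $2T$.
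\end{theorem}

The labelling is modelled on the keys of Lascoux and Sch\"utzenberger \cite{LS}. See \cite{Ma} for their behaviour under RSK, and \cite{AGL} for their use in last passage percolation on staircases. We give a direct proof.

\begin{proof}
Fix $x_0$, not an endpoint, and consider $z\ge x_0$. Call an arc \emph{old} if it starts before $x_0$. Call a chain old if it contains an old arc, or equivalently if its outermost arc is old. Let $N_k(z)$ be the least number of old chains in a $k$-family of optimal size $\Lambda_k(z)$. A family attaining both optima is called \emph{best}. We claim that
\begin{equation}\label{claim}
N_k(z)=\#\{\text{labels smaller than $x_0$ in the first $k$ rows}\}.
\end{equation}
Taking $k$ large and varying $x_0$, this shows that the smallest label present at $z$ is the smallest left endpoint of an arc containing $z$. The theorem then follows.

At $z=x_0$ both sides of (\ref{claim}) equal $\min(k,\ell)$, where $\ell$ is the number of rows. Denote values just before and just after a jump by $-$ and $+$. The right side of (\ref{claim}) has two properties.
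\begin{itemize}
\item[(i)] $N_k-N_{k-1}\in\{0,1\}$, and it is $0$ for $k>\ell$. If $\lambda_k=\lambda_{k+1}$, then $2N_k\le N_{k-1}+N_{k+1}$.
\item[(ii)] If $\lambda_k^+>\lambda_{k+1}^+$, then $N_k^+=N_k^-$.
\end{itemize}
They determine $N^+$ from $N^-$: on each block the increments are zeros followed by ones, with known sum. So it suffices to prove (i) and (ii) for the left side.

We encode $k$-families as integer flows of value $k$ from a source $\mathsf s$ to a sink $\mathsf t$. Each arc is an edge of capacity and weight $1$. The other edges have weight $0$ and infinite capacity. They lead from $\mathsf s$ to a gate $\mathsf o$, from $\mathsf o$ to the old arcs, from $\mathsf s$ to the other arcs, from each arc to the arcs inside it, and from $\mathsf s$ and all arcs to $\mathsf t$. The flow on $\mathsf{so}$ is the number of old chains.

A difference $F-F'$ of flows decomposes into simple $\mathsf s$--$\mathsf t$ paths and simple cycles, which traverse each edge in the direction given by the sign of $F-F'$. Let $U$ be one of these, or a part of a cycle between $\mathsf s$ and $\mathsf t$. Then $F-U$ and $F'+U$ are flows with the same total weight as $F$ and $F'$.

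\emph{Proof of (i).} Let $F,F'$ be best for $k$ and $k-1$. Take a path $U$ in the decomposition. It uses $\mathsf{so}$ a number $g\in\{0,1\}$ of times. Both $F-U$ and $F'+U$ are optimal, so $N_k-N_{k-1}=g$. For $k>\ell$ we can add empty chains, so $g=0$. If $\lambda_k=\lambda_{k+1}$, take $F,F'$ best for $k+1$ and $k-1$. Then $F-U$ and $F'+U$ are $k$-flows of total weight $2\Lambda_k$. Both are therefore optimal, which gives the inequality.

\emph{Proof of (ii).} We first show $N_k^+\le N_k^-$. The old events are those strictly to the left of the path $\gamma(t)=x_0+T-t$. A chain which is not old lies on a path $\ge\gamma$. Hence a best family before the jump is carried by ordered paths $\pi$ with $\pi_i\ge\gamma$ for $i>N_k^-$. Let $\pi'$ be optimal after the jump. By Lemma~\ref{planar}(a), so is $\pi\vee\pi'$, and it has at most $N_k^-$ old chains.

Now suppose $\lambda_k^+>\lambda_{k+1}^+$ and $N_k^+<N_k^-$. Let $F,F'$ be best before and after the jump, and let $e$ be the arc that starts or ends there. No other arc present lies inside $e$, so the only edge leaving $e$ goes to $\mathsf t$. The decomposition of $F-F'$ has a cycle $U$ using $\mathsf{so}$ forwards. If $U$ avoided $e$, then $F-U$ would be optimal before the jump with fewer old chains than $F$. So $U$ contains $e$, and hence $\mathsf t$. Split it into $U_1$, from $\mathsf s$ through $\mathsf o$ to $\mathsf t$, and $U_2$, from $\mathsf t$ to $\mathsf s$.

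If $e$ ends at the jump, then $e$ is traversed forwards and lies in $U_1$. So $F-U_2$ is a $(k+1)$-flow before the jump, and $F'+U_2$ is a $(k-1)$-flow after it. Comparing weights gives $\lambda_{k+1}^-\ge\lambda_k^+>\lambda_{k+1}^+$. The box is thus removed from row $k+1$, and $\Lambda_k$ does not change. Then $F'$ is optimal before the jump as well, a contradiction.

If $e$ starts at the jump, it lies in $U_2$. Now $F-U_1$ is a $(k-1)$-flow before the jump with $N_k^--1$ old chains. Also $F'+U_1$ is a $(k+1)$-flow after it with at most $N_k^-$ old chains. Comparing weights gives $\lambda_{k+1}^+\ge\lambda_k^-$. Since $\lambda_k^+>\lambda_{k+1}^+$, the box is added to row $k$, we have $\lambda_k^-=\lambda_{k+1}^-$, and both flows are optimal. Deleting $e$ from $F'+U_1$ leaves an optimal $(k+1)$-family before the jump. Hence $N_{k-1}^-+N_{k+1}^-<2N_k^-$, contradicting (i).
\end{proof}

Let $[a,b]\subset[-T,T]$ and $D=\lambda_k-\lambda_{k+1}$. Let $\sE_T$ be the event that $\lambda_{k-1}>\lambda_k$ and $\lambda_{k+1}>\lambda_{k+2}$ on $[a,b]$, with $\lambda_0=\infty$. On $\sE_T$ we distinguish three types:
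\begin{itemize}
\item at $a$, row $k$ has the larger of the two labels, and $\min_{[a,b]}D\ge0$;
\item at $a$, row $k$ has the smaller label, and $\min_{[a,b]}D\ge1$;
\item at $a$, row $k$ has the smaller label, and $\min_{[a,b]}D=0$.
\end{itemize}
The two labels are exchanged in the third type only. Let $\sigma_T$ be its indicator.

\begin{proposition}\label{discGibbs}
Condition on the configuration outside $\{k,k+1\}\times(a,b)$, on $\sE_T$ and on the type. Then $\lambda_k,\lambda_{k+1}$ are two independent random walk bridges, with jumps $\pm1$ at rate $1$ each, conditioned on $\sE_T$ and on the stated value of $\min D$.
\end{proposition}
\begin{proof}
Replacing the pair by another one of the same type in $\sE_T$ changes no label at $b$, no creation and no removal. So it changes no lifetime. Lebesgue measure on the jump positions is proportional to the law of the walks.
\end{proof}

\section{Edge scaling}\label{sect4}

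\begin{proposition}\label{multi}
In the coupling {\rm(P1)}, for every $k$, $L_T(\bx,s;\by,t)\to\cL(\bx,s;\by,t)$ in probability, uniformly on compact sets.
\end{proposition}

The lower bound follows by approximating optimal families. For the upper bound we use (P2), where the limit law is known, and tilt the environment so that the optimal family passes through prescribed points.

\begin{proof}
\emph{Step 1: $(\cL-L_T)_+\to0$ in probability, uniformly on compact sets.}
The variables $\Xi_T$ of Lemma~\ref{chain} are tight. So it suffices to show the following for almost every outcome. If $\bu_T\to\bu=(\bx,s;\by,t)$ along a subsequence on which $\Xi_T$ is bounded, then $\liminf L_T(\bu_T)\ge\cL(\bu)$.

Let $\pi$ be optimal for $\bu$. Length is additive, and its definition as an infimum gives $\limsup_{\delta\to0}\|\pi_i|_{[s+\delta,t]}\|\le\|\pi_i\|$. By (L1),
\[
\|\pi_i|_{[s,s+\delta]}\|\le-(\pi_i(s+\delta)-x_i)^2/\delta+C\delta^{1/4}.
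\]
Together these imply that, as $\delta\to0$,
\begin{equation}\label{ends}
\|\pi_i|_{[s,s+\delta]}\|\to0,\qquad(\pi_i(s+\delta)-x_i)^2/\delta\to0,
\end{equation}
and likewise at $t$. By Lemmas~\ref{planar}(b) and \ref{chain}, the value of $L_T$ from the starting points of $\bu_T$ to $(\pi(s+\delta),s+\delta)$ has lower limit at least $-o_\delta(1)$. The same holds at the other end.

On $[s+\delta,t-\delta]$ the $\pi_i$ are at least $3\eta$ apart, for some $\eta\in(0,1)$. Partition this interval with mesh at most $\theta$. Join consecutive points $p,p'$ on the graph of each $\pi_i$ by an optimal path for $L_T$. Suppose this path reaches a point $q$ at horizontal distance $\eta$ from $p$. With $p_-=p-(0,\theta)$ and $p'_+=p'+(0,\theta)$, superadditivity, (P1) and (L1) give
\begin{align*}
L_T(p;p')&\le L_T(p_-;q)-L_T(p_-;p)+L_T(q;p'_+)-L_T(p';p'_+)\\
&\le-\eta^2/2\theta+C\theta^{1/4}+o(1).
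\end{align*}
But $L_T(p;p')\to\cL(p;p')\ge\|\pi_i\|-C$, with $C$ independent of $\theta$. For small $\theta$ and large $T$ this is impossible. The $k$ concatenated paths are therefore disjoint, and their rescaled weight has lower limit at least $\sum_i\|\pi_i|_{[s+\delta,t-\delta]}\|$. Let $\delta\to0$.

\emph{Step 2: convergence at a fixed $\bu$ with $x_1<\dots<x_k$ and $y_1<\dots<y_k$.}
Step 1 and the convergence in law in (P2) imply that $L_T(0^k,s-1;0^k,t+1)$ converges in probability to the corresponding value of $\cL$. Put
\[
f=\cL(0^k,s-1;\cdot,s),\qquad S=\cL(\cdot,s;\cdot,t),\qquad g=\cL(\cdot,t;0^k,t+1).
\]
The variables $L_T(\bu)$ are tight, by Step 1 and the bound by $k$ single paths. Let $(\cL,X)$ be a limit in law of $(\cL,L_T(\bu))$ along a subsequence. By (P1) and the independence of the Poisson process in the three strips, $f$, $g$ and $(S,X)$ are independent. Superadditivity and Step 1 give
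\begin{equation}\label{tilt}
f(\bx)+X+g(\by)\le\cL(0^k,s-1;0^k,t+1)\le\sup_{\bx',\by'}\big(f(\bx')+S(\bx';\by')+g(\by')\big).
\end{equation}
The supremum is finite, being at most $k\cL(0,s-1;0,t+1)$.

Represent $f$ by (\ref{GT}). Let $\varphi$ be a sum of tent functions of height $1$ with disjoint supports and peaks at $x_1,\dots,x_k$. Let $f^A$ be obtained by replacing $B_1$ with $B_1+A\varphi$. Raising the top line preserves non-intersection. So, by the Gibbs property and the Cameron--Martin theorem, the law of $f^A$ is absolutely continuous with respect to that of $f$. Define $g^A$ in the same way, using time reversal. By independence, the inequality between the outer terms of (\ref{tilt}) holds almost surely for $f^A,g^A$ and all integers $A\ge1$.

The tilt adds $A\Gamma$ to the expression maximized in (\ref{GT}) at $\bx'$, where
\[
\Gamma=\sum_{i\ge1}\varphi(x'_i)-\sum_{i\ge2}\varphi(z_{i,1})\le k,\qquad x'_{i-1}\le z_{i,1}\le x'_i .
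\]
The value $\Gamma=k$ is attained at $\bx'=\bx$, so the tilted supremum is at least $2kA-C$. Take $\bx',\by'$ within $1/A$ of this supremum, together with their optimal arrays. Then $\Gamma\to k$ as $A\to\infty$. Thus $\varphi(x'_i)\to1$ and $\varphi(z_{i,1})\to0$. This forces $\bx'\to\bx$ and, eventually, $x_{i-1}\le z_{i,1}\le x_i$. The same array can then be used for $\bx$, so $f^A(\bx)\ge f^A(\bx')-o(1)$. The same argument applies to $g^A$. Hence $X\le S(\bx';\by')+o(1)$, and $X\le\cL(\bu)$. With Step 1, $L_T(\bu)\to\cL(\bu)$ in probability.

\emph{Step 3: uniform upper bound.}
Every subsequence has a further one along which Step 1, and Step 2 for all rational arguments, hold almost surely. Let $\bu_T\to\bu$ along it. Follow an optimal family from $(\bx,s-1)$ to $(\bx,s)$ and use (\ref{ends}) and continuity. This gives rational $(\bx',s')$ arbitrarily close to $(\bx,s)$, with $s'<s$, distinct coordinates, and $\cL(\bx',s';\bx,s)\ge-\e$. Choose $(\by',t')$ with $t'>t$ similarly. Superadditivity gives
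\[
\limsup L_T(\bu_T)\le\cL(\bx',s';\by',t')+2\e .
\]
Continuity of $\cL$ finishes the proof.
\end{proof}

In particular, (\ref{quad}) holds for $\cL$, also with absent paths.

\begin{proof}[Proof of Theorem~\ref{thmConv}]
Fix a compact set of points $(y,t)$. By Lemma~\ref{far},
\[
L_T(\bx,0;y^k,t)\le k\Theta_T-c|\bx|^2,\qquad L_T(0^k,0;y^k,t)\ge-\Theta_T .
\]
Take an almost surely convergent subsequence in Proposition~\ref{multi}. Then $\cL$ satisfies the same bounds with $\Theta=\liminf\Theta_T$, which has all moments by Fatou's lemma. So the maximizers in (\ref{greene}), after rescaling, and in (\ref{defh}) satisfy
\begin{equation}\label{roots}
|\bx|^2\le C\Theta_T,\qquad\text{respectively}\qquad|\bx|^2\le C\Theta .
\end{equation}
Continuity and uniform convergence follow from Proposition~\ref{multi}. The bounds also show that $\h_k(y,t)$ has all moments.

At a single point, \cite{F} gives convergence of the point process to the GOE edge process, with all moments. This identifies the one-point law and shows that $\h_k(y,t)\to-\infty$ as $k\to\infty$. Hence each $\eta_T(f_i;y_i,t_i)$ converges in probability. The same theorem and H\"older's inequality make the products in (\ref{moments}) uniformly integrable.
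\end{proof}

\begin{lemma}\label{osc}
For all $k$ and $p$, the probability that $\h_k$ oscillates by more than $\delta^{1/3}$ on $[0,\delta]$ is $\Or(\delta^p)$.
\end{lemma}
\begin{proof}
Let $H_k=\h_1+\dots+\h_k$ and $M=\delta^{-1/2}$. By (\ref{roots}), with probability $1-\Or(\delta^p)$ the maximizers for all $y\in[0,1]$ lie in $[-M,M]^k$. Then (\ref{quad}) places $H_k(y)-H_k(0)$ between the two increments $\cL(x^k,0;y^k,1)-\cL(x^k,0;0^k,1)$, $x=\pm M$. By (L3) and (L4), as processes in $y$ these have the law of $\sum_{i\le k}(B_i(y)-B_i(0))\pm2kMy$. The bounded density in (L4) gives Gaussian tails on the scale $\delta^{1/2}$. Finally $\h_k=H_k-H_{k-1}$.
\end{proof}

\section{Small gaps at the edge of the GOE}\label{sect5}
The correlation functions $\rho^{(m)}$ of $(a_k)$ are Pfaffians of a $2\times2$ matrix kernel $G$ \cite[Sections 2 and 6]{F}. Its entries satisfy $G_{21}(x,y)=-G_{12}(y,x)$ and
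\begin{align*}
G_{11}(x,y)&=\int_0^\infty\big(\Ai(x+s)\Ai'(y+s)-\Ai'(x+s)\Ai(y+s)\big)\dx s,\\
G_{12}(x,y)&=\int_0^\infty\Ai(x+s)\Ai(y+s)\dx s+\tfrac12\Ai(x)\Big(1-\int_y^\infty\Ai(s)\dx s\Big).
\end{align*}
Moreover $G_{22}(x,y)+\frac14\sgn(x-y)$ is smooth and antisymmetric. Since $G_{11}(x,y)=(x-y)n(y)+\Or((x-y)^2)$, we have on compact sets
\begin{align}
\rho^{(2)}(x,y)&=\tfrac14|x-y|\,n(y)+\Or((x-y)^2),\label{rho2}\\
\rho^{(3)}(x,y,z)&\le C(x-y)(y-z)\qquad(x>y>z).\label{rho3}
\end{align}
For (\ref{rho3}), note that the Pfaffian extends smoothly to $x\ge y\ge z$ and has two equal rows if $x=y$ or $y=z$. Finally, differentiating $\rho^{(1)}(x)=G_{12}(x,x)$ and comparing with (\ref{defn}) gives
\begin{equation}\label{rho1}
(\rho^{(1)})''(x)-x\rho^{(1)}(x)=\tfrac32n(x).
\end{equation}

\begin{proposition}\label{gaps}
For $0\le\varphi\in C_c^\infty(\R)$, the quantity
\[
q_k(\varphi;\e)=2\e^{-2}\,\E\big[\varphi\big(\tfrac12(a_k+a_{k+1})\big);\,a_k-a_{k+1}<\e\big]
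\]
increases to a limit $q_k(\varphi)$ as $\e\downarrow0$. With $q_0=0$,
\begin{equation}\label{qid}
\sum_kq_k(\varphi)=\tfrac14\int\varphi\,n,\qquad
3\big(q_{k-1}(\varphi)+q_k(\varphi)\big)=\E\big[\varphi''(a_k)-a_k\varphi(a_k)\big].
\end{equation}
\end{proposition}
\begin{proof}
Consider $N$ eigenvalues $x_1>\dots>x_N$ with density $P\propto\prod_{i<j}(x_i-x_j)\prod_ie^{-x_i^2/2}$. The midpoint $x$ and the gap $r$ of $x_k,x_{k+1}$ have a joint density $r\,v_k(x,r)$. The function $v_k$ decreases in $r$. Indeed, the factors $e^{-r^2/4}$ and $(x-x_j)^2-r^2/4$ decrease, and the domain of integration shrinks. So the finite $N$ version $q_k^N(\varphi;\e)$ is monotone in $\e$, and so is its edge limit. By monotone convergence and (\ref{rho2}) we get the first identity in (\ref{qid}). Pairs that are not neighbours contribute $\Or(\e^2)$ by (\ref{rho3}).

Fix $x_k=x$, and let $\langle\cdot\rangle$ be the integral against $P$ over the other variables. Then $p=\langle1\rangle$ is the density of $x_k$. Put $w=e^{-x^2/2}$ and
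\[
\Phi=v_{k-1}(x,0)+v_k(x,0),\qquad v_0=v_N=0 .
\]
Let $e_1,e_2$ be the elementary symmetric functions of $u_j=1/(x-x_j)$, $j\ne k$. Differentiating twice in $x$ gives
\[
w\,(p/w)'=\langle e_1\rangle,\qquad w\,(p/w)''=2\langle e_2\rangle+\Phi ,
\]
where $\Phi$ comes from the boundaries $x_{k\pm1}=x$. Next, the identities $u_j-u_i=(x_j-x_i)u_iu_j$ and $x_ju_j=xu_j-1$ give
\[
\sum_{j\ne k}\partial_j(u_jP)=(e_2-xe_1+N-1)P .
\]
Upon integration only the same two boundaries contribute, so $\Phi=\langle e_2\rangle-x\langle e_1\rangle+(N-1)p$. Eliminating $\langle e_1\rangle$ and $\langle e_2\rangle$ yields
\[
3\Phi=p''+(2N-1-x^2)p .
\]
Now set $x_k=\sqrt{2N-1}+2^{-1/2}N^{-1/6}a_k^N$, and let $q_k^N(\varphi)=\lim_{\e\downarrow0}q_k^N(\varphi;\e)$ in these units. Then
\begin{equation}\label{finiteN}
3\big(q^N_{k-1}(\varphi)+q^N_k(\varphi)\big)=\E\big[\varphi''(a^N_k)-(1+o(1))a^N_k\varphi(a^N_k)\big],
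\end{equation}
where the $o(1)$ is uniform in $k$ and on the support of $\varphi$.

It remains to exchange the limits in $N$ and $\e$. Monotonicity gives $\liminf_Nq_k^N(\varphi)\ge q_k(\varphi)$. Sum (\ref{finiteN}) over $k$, and use the convergence of the one-point density and (\ref{rho1}). This gives $\sum_kq_k^N(\varphi)\to\frac14\int\varphi\,n=\sum_kq_k(\varphi)$. Hence every term converges, and (\ref{finiteN}) becomes the second identity.
\end{proof}

\section{Proofs of Theorems~\ref{thmStruct} and \ref{thmInt}}\label{sect6}

\subsection{The Gibbs property}
\begin{proof}[Proof of Theorem~\ref{thmStruct}(a)]
Apply Proposition~\ref{discGibbs} on $T^{2/3}I$. Let $Q_T$ be the law of the rescaled pair of bridges conditioned on $\min D$, but not on $\sE_T$. Suppose the boundary values converge, with limiting gaps $r,r'>0$. For the first two types $Q_T\to Q^0$, by the invariance principle for bridges.

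For the third type we claim $Q_T\to Q^1$. By the local limit theorem and the reflection principle, the conditioning has probability at least a power of $1/T$. So the number of jumps is still $4(b-a)T^{2/3}(1+o(1))$ in probability. Given this number, the jump positions are uniform. The sum and the gap are independent simple random walk bridges, the gap being conditioned to have minimum $0$.

Cut the gap walk at its first zero, reverse the second part in time, translate it to start at $0$, and append one down step. This is a bijection onto first passage bridges. These converge to the Brownian first passage bridge from $r$ to $-r'$ \cite{BCP,Bet}. Cut the latter at its first zero and undo the reversal, an almost surely continuous operation. The result is the gap under $Q^1$, which proves the claim.

Let $V_T$ be the rescaled pair and $Y_T$ the remaining data. Sample $V'_T$ independently from $Q_T$. By Proposition~\ref{discGibbs}, the law of $(Y_T,\sigma_T,V_T,V'_T)$, restricted to the set where both pairs avoid the neighbouring lines, is symmetric in the two pairs. This set is open. So the symmetry passes to every subsequential limit $(Y,\sigma,V,V')$, in which $V'$ has conditional law $Q^\sigma$.

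If the conditional probability of $\sE$ given $(Y,\sigma)$ is positive, the neighbouring lines bound an open corridor containing the boundary values. Then $Q^\sigma(\sE)>0$. The symmetry now says that, given $(Y,\sigma)$ and $\sE$, the pair $V$ has law $Q^\sigma(\,\cdot\,|\sE)$. There is no contact under $Q^0$ and exactly one under $Q^1$. Hence $\sigma=\mathbf 1_\sC$ on $\sE$, which proves (a).
\end{proof}

We record two consequences. On $\sE$, the set $Z_k\cap I$ has at most one point. Also, in the coupling (P1),
\begin{equation}\label{swap}
\Pb\big(\sE\cap\{\sigma_T\ne\mathbf 1_\sC\}\big)\to0 .
\end{equation}
Indeed, the pairs $(\h,\sigma_T)$ have the same limit points as $(\h^T,\sigma_T)$, and their first marginal is fixed.

\subsection{Counting the contacts}
Fix $k$ and $M$. Write $R=R_k$ and $\bar\h=\frac12(\h_k+\h_{k+1})$. Take $I=[0,\delta]$ and $\eta=\delta^{1/3}$. Let $\sG$ be the event that
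\begin{itemize}
\item $R(0)\le3\eta$, and $|\h_j(\delta)-\h_j(0)|\le\eta$ for $j=k,k+1$;
\item $\h_{k-1}\ge\h_k(0)+20\eta$ and $\h_{k+2}\le\h_{k+1}(0)-20\eta$ on $I$, where $\h_0=\infty$.
\end{itemize}
It depends only on the data conditioned on in Theorem~\ref{thmStruct}(a).

By Lemma~\ref{osc}, outside an event of probability $\Or(\delta^p)$ for every $p$, the lines $k-1,\dots,k+2$ oscillate by at most $\eta$ on $I$. We assume this below. Then $\sG$ implies $\sE$. Moreover,
\begin{equation}\label{fail}
\text{if $\min_IR\le\eta$ and $\sG$ fails, then $R_{k-1}\le22\eta$ on $I$ or $R_{k+1}\le22\eta$ on $I$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmStruct}(b)]
Call $I$ \emph{bad} if it contains a point of $Z_k$ with height in $[-M,M]$ and $\sG\cap\sE$ fails. Define bad translates of $I$ likewise. By (\ref{fail}), a bad interval has two adjacent gaps of size $\Or(\eta)$ at its left end. By (\ref{rho3}) its probability is $\Or(\eta^4)=\Or(\delta^{4/3})$.

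Hence the expected number of bad closed dyadic subintervals of $I$ is $\Or(\delta^{4/3})$, and their number is almost surely finite. Consider a contact with height in $[-M,M]$ in a bad $I$. It lies in a half of a bad subinterval, such that this half is not bad. On that half $\sE$ holds. So the contact is not in $Z_{k\pm1}$, and it is the only point of $Z_k$ there. Therefore
\begin{equation}\label{badcount}
\E\big[\#\{y\in Z_k\cap I:|\h_k(y)|\le M\};\,(\sG\cap\sE)^c\big]=\Or(\delta^{4/3}).
\end{equation}
On $\sE$ there is at most one contact. Since $M$ is arbitrary, (b) follows, and $\nu_k$ is finite on compact sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmInt}]
Let $0\le\varphi\in C_c^\infty(\R)$, and choose $M$ so that the support of $\varphi$ lies in $[-M+1,M-1]$. We show that
\begin{equation}\label{kac}
\nu_k(\varphi)=\lim_{\e\downarrow0}2\e^{-2}\,\E\big[\varphi(\bar\h(0));\,R(0)<\e\big].
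\end{equation}
Put $\e=\delta^2$ and $J=[\delta/3,2\delta/3]$. Let $O$ be the Lebesgue measure of $\{y\in J:R(y)<\e\}$. By stationarity,
\begin{align}
\tfrac\delta3\,\E\big[\varphi(\bar\h(0));R(0)<\e\big]
&=\E\int_J\varphi(\bar\h(y))\mathbf 1_{\{R(y)<\e\}}\dx y\nonumber\\
&=\E\big[\varphi(\bar\h(0))\,O;\,\sG\cap\sE\big]+o(\delta\e^2).\label{occ}
\end{align}
Here replacing $\bar\h(y)$ by $\bar\h(0)$ costs $\Or(\delta\e^2\eta)$ by (\ref{rho2}). Inserting $\sG\cap\sE$ costs $\Or(\delta\e^2\eta^2)$ by (\ref{fail}) and (\ref{rho3}).

A three-dimensional Bessel bridge is the norm of a Brownian bridge in $\R^3$, whose endpoint has a random direction. So on $\sG$ we have $Q^\sigma(\sE^c)=\Or(\delta^p)$ for $\sigma=0,1$ and all $p$. We may thus apply Theorem~\ref{thmStruct}(a) with $Q^\sigma$ in place of $Q^\sigma(\,\cdot\,|\sE)$.

Under $Q^0$ the probability of $R(y)<\e$ is $\Or(\e^3\delta^{-3/2})$ for $y\in J$. The contribution to (\ref{occ}) is therefore $o(\delta\e^2)$.

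Under $Q^1$, given $\tau$, the gap $R(y)$ at $y\in J$ is the norm of an isotropic Gaussian vector in $\R^3$. Its mean has norm at most $15\eta|y-\tau|/\delta$. Each coordinate has variance at least $\frac43|y-\tau|$, and this variance is $(4+o(1))|y-\tau|$ when $|y-\tau|=o(\delta)$. Substitute $y=\tau+\e^2u$. The probability of $R(y)<\e$ is at most $\min(1,C|u|^{-3/2})$. For bounded $u$ it converges to $\Pb(4|u|\,|\zeta|^2<1)$, with $\zeta$ a standard Gaussian vector in $\R^3$. The integral of this limit over $u\in\R$ is $\frac12\E|\zeta|^{-2}=\frac12$. Thus, uniformly on $\sG$,
\[
Q^1(O\,|\,\tau)=\e^2\big(\tfrac12\mathbf 1_{\{\tau\in J\}}+o(1)\big)
\]
if $\tau$ is at distance at least $\e$ from the endpoints of $J$. In all cases $Q^1(O\,|\,\tau)\le C\e^2$.

Since $\nu_k$ is locally finite, a contact with height in $[-M,M]$ occurs in $I$ with probability $\Or(\delta)$. It occurs within $\e$ of the endpoints of $J$ with probability $\Or(\e)$. So (\ref{occ}) equals
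\[
\tfrac{\e^2}2\,\E\big[\varphi(\bar\h(0));\,\sG\cap\sE\cap\sC,\ \tau\in J\big]+o(\delta\e^2).
\]
By (\ref{badcount}) and Lemma~\ref{osc}, the last expectation is $\frac\delta3\nu_k(\varphi)+o(\delta)$. This proves (\ref{kac}).

As $\h_k(0)$ has the law of $2^{-2/3}a_k$, jointly in $k$, (\ref{kac}) reads
\[
\nu_k(\varphi)=2^{4/3}q_k\big(\varphi(2^{-2/3}\,\cdot)\big).
\]
Proposition~\ref{gaps} now gives (\ref{local}) and the total intensity, first for $\varphi\ge0$ and then by linearity. Its monotonicity statement gives $\rho_k>0$. Let $\varphi\uparrow1$ with $\varphi''\to0$ uniformly. Then $\rho_{k-1}+\rho_k=-\frac43\E\h_k(0)<\infty$, which is (\ref{rho}). The almost sure density follows from the mixing in (L1) and the ergodic theorem.
\end{proof}

\subsection{The crossing curves}
\begin{proof}[Proof of Theorem~\ref{thmStruct}(c)]
Start on any line and switch to the touching line at each contact. By (b) this defines a continuous curve in both directions, unless its line index tends to infinity at a finite position. We first exclude this. By stationarity and reflection it suffices to consider a curve that starts on line $j$ at $0$ and escapes before a fixed $y>0$. There are then points
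\[
0=z_1=\dots=z_{j-1}\le z_j\le z_{j+1}\le\dots\le y,\qquad R_i(z_i)=0\quad(i\ge j).
\]
Put $H(\by)=\max_\bx\cL(\bx,0;\by,1)$. For $z\ge0$ let $m_K(z)=H(0,z^K)-H(z^K)$, so that $m_0=\h_1(0)$. The inequality (\ref{quad}) passes to $H$. Apply it to the endpoints $(0,z^K)$ and $(-\infty,z'^K)$ with $z\le z'$: this shows that $m_K$ is nondecreasing. Apply it to $(0,z^{K-1},+\infty)$ and $z^{K+1}$: this gives $m_K(z)\ge m_{K-1}(z)-R_K(z)$. By induction, for all $K\ge j$,
\begin{equation}\label{mK}
m_K(y)\ge\h_1(0)-\sum_{i\le K}R_i(z_i)=\h_j(0).
\end{equation}

Let $\bx$ be a maximizer for $H(0,y^K)$. Removing its first path shows that $\cL(x_1,0;0,1)\ge m_K(y)$. By (\ref{mK}) and the parabolic decay of $\cL$, there is an integer $M$, independent of $K$, with $x_1\ge-M$. Put $\mathbf v=(-M)^{K+1}$. Then (\ref{quad}) gives
\begin{align*}
m_K(y)-\h_{K+1}(y)&\le\cL(\bx,0;(0,y^K),1)-\cL(\bx,0;y^{K+1},1)\\
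&\le\cL(\mathbf v,0;(0,y^K),1)-\cL(\mathbf v,0;y^{K+1},1).
\end{align*}
For fixed $M$, by (\ref{GT}), the last expression has the law of the maximum in (L4) with $K+1$ lines on $[M,M+y]$. It is thus $\Or(\sqrt K)$ in probability. On the other hand $\Pb(a_K>-u)\le Cu^{3/2}/K$ for $u\ge1$, by Markov's inequality. So $\h_{K+1}(y)/\sqrt K\to-\infty$ in probability. Almost surely, for every $M$, the resulting upper bound on $m_K(y)$ has lower limit $-\infty$. This contradicts (\ref{mK}).

Let $g_j$ be the curve through line $j$ at $0$. These curves rearrange to $(\h_k)$ and cross whenever they meet. Suppose two of them meet twice. This happens within an interval with integer endpoints, during which both stay among the first $K$ lines, for some $K$. By (b), the interval has a dyadic partition in which no cell meets both $Z_i$ and $Z_{i+1}$, for any $i\le K$.

Choose a subsequence along which, almost surely, $\h^T\to\h$ and the event in (\ref{swap}) eventually fails for each dyadic interval and each index. Consider a cell and $i\le K$. If the cell misses $Z_i$, rows $i$ and $i+1$ have different lengths throughout it for large $T$. If it meets $Z_i$, then $\sE$ holds, there is exactly one contact, and the labels of these rows are exchanged. So for large $T$ two labels follow our two curves from cell to cell. They exchange their order twice, which is impossible.
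\end{proof}

\subsection{Comparison with Dyson's Brownian motion}
\begin{proof}[Proof of Corollary~\ref{corDyson}]
The stationary $N$-particle process is a reversible diffusion without collisions \cite{RS}. In the edge scaling its diffusion coefficient does not depend on $N$. Let $F$ be a smooth compactly supported function of particles $k$ and $k+1$. The forward and backward martingale decomposition \cite{LZ} and Doob's inequality give
\[
\E\sup_{[0,1]}F^2\le C\,\E\big[F^2+|\nabla F|^2\big],
\]
with $C$ independent of $N$. This passes to the continuous limit $X$, first for suprema over finite sets.

Take for $F$ a cutoff in the midpoint, multiplied by a smoothed version of the function $\min\{1,\log_+(1/r)/\log(1/\e)\}$ of the gap $r$. By (\ref{rho2}) the right side is $\Or(1/\log(1/\e))$. Hence $X_k$ and $X_{k+1}$ almost surely never meet. By Theorem~\ref{thmInt}, $\h_k$ and $\h_{k+1}$ almost surely do.

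By reversibility, the normalized covariance of the top particle has the form $c(u)=\int e^{-u\theta}\mu(\dx\theta)$ for a probability measure $\mu$. So $c(mu)\ge c(u)^m$ for integers $m\ge1$. This passes to $X_1$, since the rescaled top eigenvalue has bounded moments \cite{LR}. The covariance of $\h_1$ is positive near $0$ and is $\Or(e^{-c'u^3})$ at infinity \cite{BBF}. It therefore violates the inequality.
\end{proof}

\appendix
\section{Some bounds}
The first lemma is a chaining argument of the kind used in \cite{DOV,DV}. Throughout, $T$ is large.

\begin{lemma}\label{chain}
Fix $k$ and $n$. There are a constant $C$ and variables $\Xi_T\ge0$, with every moment bounded in $T$, such that
\[
L_T(x^k,s;y^k,t)\ge-\Xi_T\,\delta^{1/4}-C(y-x)^2/\delta
\]
for all $(x,s),(y,t)\in[-n,n]^2$ with $\delta=t-s\ge T^{-1/4}$.
\end{lemma}
\begin{proof}
Let $J$ be maximal with $3\cdot2^J\le T^{1/3}$, and let $\Gamma_j=4^{-j}\Z\times8^{-j}\Z$ for $0\le j\le J$. Consider two points of $\Gamma_j\cap[-n-1,n+1]^2$ with duration $0<\theta\le(64+2n)8^{-j}$ and displacement $|d|\le T^{1/3}\theta$. Let $Y$ be the negative part of $L_T+2kd^2/\theta$, for $k$ paths between them. By (P2) and $\sqrt{1-z}\ge1-z$, we have $\|Y\|_p\le C_p8^{-j/3}$. There are $\Or(32^{2j})$ such pairs. If $Y_j$ is the maximum over them, then $\Xi'=\sum_{j\le J}8^{j/4}Y_j$ has bounded $L^p$ norm for all large $p$.

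Choose $p_j\in\Gamma_j$ within $4^{-j}$ of $x$ in space, at a time in $s+[8^{-j},2\cdot8^{-j})$. Choose $q_j$ similarly before $(y,t)$. Let $j_0\ge0$ be minimal with $8^{1-j_0}\le\delta$. Apply superadditivity along
\[
(x,s),\ p_J,\dots,p_{j_0},\ q_{j_0},\dots,q_J,\ (y,t).
\]
All steps lie within the light cone. The first and last contribute at least $-CT^{-1/3}$, since $W\ge0$. A step between levels $j+1$ and $j$ contributes at least $-Y_{j+1}-C2^{-j}$. The middle step lasts at least $\delta/2$, and contributes at least $-Y_{j_0}-C2^{-j_0}-C(y-x)^2/\delta$. Summing gives the claim with $\Xi_T=C(1+\Xi')$.
\end{proof}

\begin{lemma}\label{far}
Fix $k$ and a compact subset of $\R\times(0,\infty)$. There are $c>0$ and variables $\Theta_T\ge0$, with every moment bounded in $T$, such that for all $(y,t)$ in this set and all $x\in\R$,
\[
L_T(x,0;y,t)\le\Theta_T-cx^2,\qquad L_T(0^k,0;y^k,t)\ge-\Theta_T .
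\]
\end{lemma}
\begin{proof}
The second bound follows from Lemma~\ref{chain}. Let the set lie in $[-n,n]\times(0,n-1]$. For $x\in[j,j+1]$, $j\in\Z$, superadditivity gives
\[
L_T(x,0;y,t)\le L_T(j,-1;0,n)-L_T(j,-1;x,0)-L_T(y,t;0,n).
\]
Apply (P2) and $\sqrt{1-z}\le1-z/2$ to the first term. Apply Lemma~\ref{chain} and translation invariance to the other two. The right side is then at most $U_j-j^2/(n+1)$, where $U_j\ge0$ has moments bounded uniformly in $j$ and $T$. A union bound shows that $\sup_j\big(U_j-j^2/(2n+2)\big)$ has bounded moments, which proves the first bound.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGL} O. Azenhas, T. Gobet, C. Lecouvey, Non symmetric Cauchy kernel, crystals and last passage percolation, arXiv:2212.06587.
\bibitem{BDR} J. Baik, P. Deift, E. M. Rains, A Fredholm determinant identity and the convergence of moments for random Young tableaux, Comm. Math. Phys. 223 (2001).
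\bibitem{BR} J. Baik, E. M. Rains, The asymptotics of monotone subsequences of involutions, Duke Math. J. 109 (2001).
\bibitem{BBF} R. Basu, O. Busani, P. L. Ferrari, On the exponent governing the correlation decay of the Airy$_1$ process, Comm. Math. Phys. 398 (2023).
\bibitem{BCP} J. Bertoin, L. Chaumont, J. Pitman, Path transformations of first passage bridges, Electron. Commun. Probab. 8 (2003).
\bibitem{Bet} J. Bettinelli, Scaling limits for random quadrangulations of positive genus, Electron. J. Probab. 15 (2010).
\bibitem{BFP} F. Bornemann, P. L. Ferrari, M. Pr\"ahofer, The Airy$_1$ process is not the limit of the largest eigenvalue in GOE matrix diffusion, J. Stat. Phys. 133 (2008).
\bibitem{BFS} A. Borodin, P. L. Ferrari, T. Sasamoto, Large time asymptotics of growth models on space-like paths II: PNG and parallel TASEP, Comm. Math. Phys. 283 (2008).
\bibitem{BOO} A. Borodin, A. Okounkov, G. Olshanski, Asymptotics of Plancherel measures for symmetric groups, J. Amer. Math. Soc. 13 (2000).
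\bibitem{BSS} O. Busani, T. Sepp\"al\"ainen, E. Sorensen, The stationary horizon and semi-infinite geodesics in the directed landscape, Ann. Probab. 52 (2024).
\bibitem{CH} I. Corwin, A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).
\bibitem{D} D. Dauvergne, Wiener densities for the Airy line ensemble, Proc. London Math. Soc. 129 (2024).
\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem{DP} D. Dauvergne, O. S. Pankratz, Geodesic networks and the disjointness gap in the directed landscape, arXiv:2602.09859.
\bibitem{DV} D. Dauvergne, B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
\bibitem{DZ} D. Dauvergne, L. Zhang, Disjoint optimizers and the directed landscape, arXiv:2102.00954.
\bibitem{F} P. L. Ferrari, Polynuclear growth on a flat substrate and edge scaling of GOE eigenvalues, Comm. Math. Phys. 252 (2004), arXiv:math-ph/0402053.
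\bibitem{Gre} C. Greene, An extension of Schensted's theorem, Adv. Math. 14 (1974).
\bibitem{GQX} Y. Gu, J. Quastel, T. Xian, Height function covariance and point-to-line coalescence in the directed landscape, arXiv:2611.33444.
\bibitem{K} C. Krattenthaler, Growth diagrams, and increasing and decreasing chains in fillings of Ferrers shapes, Adv. Appl. Math. 37 (2006).
\bibitem{La} B. Landon, Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$, arXiv:2009.11176.
\bibitem{LS} A. Lascoux, M.-P. Sch\"utzenberger, Keys \& standard bases, in: Invariant Theory and Tableaux, Springer (1990).
\bibitem{LR} M. Ledoux, B. Rider, Small deviations for beta ensembles, Electron. J. Probab. 15 (2010).
\bibitem{LZ} T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
\bibitem{Ma} S. Mason, A decomposition of Schur functions and an analogue of the Robinson--Schensted--Knuth algorithm, S\'em. Lothar. Combin. 57 (2008).
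\bibitem{MQR} K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, Acta Math. 227 (2021).
\bibitem{PS} M. Pr\"ahofer, H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002).
\bibitem{RS} L. C. G. Rogers, Z. Shi, Interacting Brownian particles and the Wigner law, Probab. Theory Related Fields 95 (1993).
\bibitem{Sa} T. Sasamoto, Spatial correlations of the 1D KPZ surface on a flat substrate, J. Phys. A 38 (2005).
\bibitem{TW} C. A. Tracy, H. Widom, On orthogonal and symplectic matrix ensembles, Comm. Math. Phys. 177 (1996).
\end{thebibliography}
\end{document}
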